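# Stably irrational cubic hypersurfaces over higher local fields: the exact range of 3-torsion

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $A_0(X)$ for the degree zero part of $CH_0(X)$. A *pointed cubic* in $\mathbf P^N_F$, with $N\ge3$, is a smooth cubic hypersurface with an $F$-point. Its *torsion order* $\operatorname{Tor}(X)$ is the least positive integer that kills $A_0(X_L)$ for every field extension $L/F$. We use the following standard facts [CL, CTP].

- $\operatorname{Tor}(X)$ divides 6. In characteristic 0 it divides 2 if $X$ contains a line, since a line gives a unirational parametrization of degree 2.
- $\operatorname{Tor}(X_L)$ divides $\operatorname{Tor}(X)$. If $L/F$ is finite, $\operatorname{Tor}(X)$ divides $[L:F]\operatorname{Tor}(X_L)$.
- If $\operatorname{Tor}(X)>1$, then $X$ is not universally $CH_0$-trivial, hence neither retract rational nor stably rational.

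We ask for which $N$ there is a pointed cubic in $\mathbf P^N$ over a given field that is not retract rational. The standard test case is $E_n=\mathbf C((t_1))\cdots((t_n))$.

### Previous results

Over subfields of $\mathbf R$, every $N$ occurs [CT]. Over $E_n$, Colliot-Thélène [CT] constructed examples for $N\le2^{n-2}+1$, and diagonal examples with $3\mid\operatorname{Tor}(X)$ for $N\le n+2$. The method of Chatzistamatiou and Levine ([CT, §2], [CL, Example 5.9]) gives $2\mid\operatorname{Tor}(X)$ for $N\le2^{n-1}$. With a $p$-adic field in place of $\mathbf C$, the last two bounds become $n+4$ and $2^{n+1}$.

Madore [Ma] found a cubic threefold over $E_2$ with $A_0(X)\neq0$. Colliot-Thélène and Pirutka [CTP] obtained $N=4$ over $p$-adic fields, number fields and $\mathbf F_q((t))$ with $3\nmid q$. Engel, de Gaay Fortman and Schreieder [EGS] have since obtained $N=4$ over $\mathbf C$.

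Very general complex hypersurfaces of degree at least 4 are now known to be stably irrational in every positive dimension [Ho, BBPZ]. For cubics of dimension at least 4 this is open; see the introduction of [BBPZ].

### New results

Let $K=k((t_1))\cdots((t_n))$, and define $h$ in the following two cases.

- **(I)** $k$ is algebraically closed of characteristic 0, $n\ge1$, and $h=n$.
- **(II)** $k$ is a finite extension of $\mathbf Q_p$ with $p\neq3$, $n\ge0$, and $h=n+2$.

**Theorem A.** *Let $K$ be as in (I) or (II), and let $N\ge3$. There is a pointed cubic $X\subset\mathbf P^N_K$ with $3\mid\operatorname{Tor}(X)$ if and only if*
$$N\le 3^h+2.$$
*The examples can be defined over $k_0(t_1,\dots,t_n)$, where $k_0=\mathbf Q$ in case (I) and $k_0$ is any dense subfield of $k$ in case (II).*

Thus the known range $N\le h+2$ for 3-torsion is replaced by the exact range $N\le 3^h+2$. For example, the proof shows that the cubic fourfold
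$$x^2y+y^2z+tz^2x=u^3+tv^3+t^2w^3$$
is not retract rational over $\mathbf C((t))$.

Call a scheme of finite type over a field *3-anisotropic* if all its closed points have degree divisible by 3. Call a form 3-anisotropic if its projective zero scheme is.

**Theorem B.** *Let $K$ be a complete discretely valued field, of any characteristic, whose residue field has a 3-anisotropic cubic form in $r$ variables.*

*(a) For $3\le N\le3r+1$ there is a pointed cubic $X\subset\mathbf P^N_K$ with $3\mid\operatorname{Tor}(X)$.*

*(b) For $3\le N\le r+1$ there is one with $A_0(X)/3\neq0$.*

A finite residue field allows $r=3$. So every $p$-adic field carries a smooth cubic threefold with $A_0(X)\neq0$. One example, over $\mathbf Q_7$, is
$$7xy(x+y)=u^3+2v^3+4w^3+uvw. \tag{1}$$
Whether $A_0$ vanishes for all smooth cubics of dimension at least 3 over $p$-adic fields is recorded as an open question by Esnault and Wittenberg [EW, §2]. The answer is therefore no.

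Finally, we enlarge the range for 2-torsion by a factor of more than four.

**Theorem C.** *For $n\ge1$ and $4\le N\le2^{n+1}+2$, there is a pointed cubic $X\subset\mathbf P^N$ over $\mathbf C(t_1,\dots,t_n)$ with $2\mid\operatorname{Tor}(X_{E_n})$.*

The table gives the bound up to which every $N\ge3$ admits a pointed cubic that is not retract rational.

| Field | Best earlier bound known to me | This paper |
|---|---|---|
| $\mathbf C((t))$, $\mathbf C(t)$ | 4 | 6 |
| $E_2$ | 4 | 11 |
| $E_3$ | 5 | 29 |
| $E_n$, $n\ge4$ | $2^{n-1}$ | $3^n+2$ |
| $p$-adic fields | 4 | 11 (10 if $p=3$) |
| totally imaginary number fields | 4 | 11 |
| $\mathbf F_q((t))$ | 4 (for $3\nmid q$) | 10 (all $q$) |

Optimality is claimed only for the 3-primary part of the torsion order. Cubics with $N>3^h+2$ may still have torsion order 2. Only Theorem C depends on [EGS].

## 2. A norm invariant and the proof of Theorem B

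### 2.1. The invariant

Let $L$ be a field and $g(w)$ a cubic form over $L$, with projective zero scheme $Z$. Let $c\in L^*$ be a value of $g$. Let $\ell=ax+by+\lambda(w)$ be a linear form with $ab\neq0$. Consider
$$X:\quad xy\,\ell(x,y,w)=g(w). \tag{2}$$
In the coordinates $(x:y:w)$, it contains $P_1=(0:1:0)$ and $P_2=(1:0:0)$.

As in [KK], let $N_Z(L)\subset L^*$ be the subgroup generated by the norms from finite extensions $L'/L$ with $Z(L')\neq\emptyset$. Put
$$B(L)=L^*/L^{*3}N_Z(L).$$
For $L'/L$ finite, the norm induces a map $B(L')\to B(L)$. If $Z(L')\neq\emptyset$, then $B(L')$ is trivial.

All nonzero values of $g$ have the same class in $B(L)$. To see this, we may assume that $Z(L)=\emptyset$ and that $w,w'$ are linearly independent. Then $g(w+sw')$ is an irreducible cubic polynomial in $s$. If $\theta$ is a root, then $Z(L(\theta))\ne\emptyset$ and $g(w)/g(w')$ is the norm of $-\theta$.

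The function $x/y$ below is the analogue of the function used in [CT, §4]. We evaluate it in $B(L)$ instead of multiplying it by a Galois symbol.

**Proposition 2.1.** *There is a homomorphism $\Phi:CH_0(X)\to B(L)$ such that*
$$\Phi(P_1)=c/b,\qquad \Phi(P_2)=a/c,\qquad \Phi(p)=N_{L(p)/L}\big((x/y)(p)\big)\ \text{ if } xy(p)\neq0.$$

*Proof.* Define $\Phi$ on zero-cycles by these formulas, with $\Phi(p)=1$ at all other closed points. Note that $Z(L(p))\neq\emptyset$ at those other points.

Let $C$ be the normalization of an integral curve in $X$, and let $\psi\in L(C)^*$. We must show that $\Phi$ kills the image of $\operatorname{div}\psi$. The vector $w$ does not vanish identically on $C$, because $X\cap\{w=0\}$ is finite.

If $xy$ vanishes on $C$, then $w$ defines a morphism $C\to Z$. Every closed point of $C$ then contributes an element of $N_Z(L)$, and we are done.

Otherwise $\phi=x/y$ lies in $L(C)^*$. For a closed point $\gamma\in C$, put $m=\operatorname{ord}_\gamma\psi$ and consider the tame symbol
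$$\partial_\gamma(\phi,\psi)=\pm\big(\phi^{m}/\psi^{\operatorname{ord}_\gamma\phi}\big)(\gamma).$$
We claim that the contribution of $m[\gamma]$ to $\Phi$ is $N_{L(\gamma)/L}\,\partial_\gamma(\phi,\psi)$. Weil reciprocity then finishes the proof.

The claim is clear if $xy(\gamma)\neq0$. If $Z(L(\gamma))\neq\emptyset$, both sides are trivial in $B(L)$.

In the remaining case $g$ is anisotropic over $L(\gamma)$, and $\gamma$ maps to $P_1$ or $P_2$. By symmetry, suppose it maps to $P_1$. Write $w/y=\pi^ew'$, where $\pi$ is a uniformizer at $\gamma$ and $w'$ is regular with $w'(\gamma)\neq0$. By (2),
$$\phi=\pi^{3e}\,\frac{g(w')}{\ell/y}.$$
The second factor is a unit with residue $g(w'(\gamma))/b$, and this residue equals $c/b$ in $B(L(\gamma))$. Hence $\partial_\gamma(\phi,\psi)=(c/b)^m$ in $B(L(\gamma))$, as claimed. ∎

### 2.2. Anisotropic forms

Let $K$ be complete and discretely valued, with valuation ring $\mathcal O$, uniformizer $t$ and residue field $\kappa$. Let $g_0,g_1,g_2$ be cubic forms over $\mathcal O$ with 3-anisotropic reductions, in disjoint and possibly empty sets of variables $w_0,w_1,w_2$. Let $g$ be a cubic form with
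$$g\equiv g_0(w_0)+tg_1(w_1)+t^2g_2(w_2)\pmod{t^3}. \tag{3}$$
The valuation of a vector means the minimum of the valuations of its coordinates.

**Lemma 2.2.** *Let $L'\supset K$ carry a valuation $v$, of any rank, that is nonnegative on $\mathcal O$ and positive on $t$. Suppose that its residue field is finite of degree prime to 3 over $\kappa$, and that $v(t)\notin3v(L'^*)$. Then every vector $w\neq0$ over $L'$ satisfies*
$$v(g(w))=\min_i\big(3v(w_i)+i\,v(t)\big).$$
*In particular, $g$ is 3-anisotropic over $K$.*

*Proof.* We have $v(t^ig_i(w_i))=3v(w_i)+iv(t)$. Those of these values that are finite are distinct modulo $3v(L'^*)$. The error term in (3) has valuation at least $3v(t)+3v(w)$, which exceeds their minimum. This proves the formula.

A finite extension of $K$ of degree prime to 3 has ramification index and residue degree prime to 3, so the formula applies to it. ∎

Every field has a 3-anisotropic cubic form in one variable. A finite field has one in three variables, the norm form of its cubic extension. By Lemma 2.2, each passage to a complete discretely valued field triples the number of variables. So in cases (I) and (II), the residue field of $K$ has such a form in
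$$r=3^{h-1} \tag{4}$$
variables. This form has a lift with coefficients in $k_0(t_1,\dots,t_n)$.

### 2.3. Proof of Theorem B

**Construction.** Lift the given form to $\mathcal O$. Restrict the lift to coordinate subspaces to obtain $g_0,g_1,g_2$ with $N-1$ variables in total, with $w_0$ nonempty. In case (b), take $w_1$ and $w_2$ empty. Choose $g$ as in (3) such that $Z$ is smooth. This is possible because the congruence class is Zariski dense.

Let $w^{(1)}$ be a variable in $w_0$ and $e_1$ the corresponding basis vector. Put $c=g(e_1)\in\mathcal O^*$.

The cubic (2) is smooth for general $\ell$, as we check on three loci.

- On $\{xy\neq0\}$, the linear system spanned by $g$ and the forms $xy\ell$ defines an immersion. So Bertini's theorem applies in every characteristic.
- At a point of $X$ with $xy=0$ and $w\ne0$, some derivative with respect to $w$ is nonzero, because $Z$ is smooth.
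- The points $P_1$ and $P_2$ are smooth because $ab\neq0$.

We may therefore choose
$$\ell\equiv tx+ty+w^{(1)}\pmod{t^2}$$
with $X$ smooth. All these choices can be made in any subfield of $K$ that contains $t$ and the coefficients of the $g_i$.

**Proof of (b).** Let $K'/K$ be finite with $Z(K')\neq\emptyset$. The reduction of $g_0$ has a nontrivial zero over the residue field of $K'$, so the residue degree is divisible by 3. Hence the valuation induces a homomorphism $B(K)\to\mathbf Z/3$. It sends $\Phi(P_1-P_2)=c^2/(ab)$ to $-2\neq0$.

**Proof of (a).** Let $L$ be the fraction field of the $t$-adic completion of $\mathcal O((u))$. It is a complete discretely valued field with uniformizer $t$ and residue field $\kappa((u))$. Give it the rank two valuation
$$v:L^*\to\Gamma=\mathbf Z\oplus\mathbf Z,\qquad v(t^j\varepsilon)=(j,\operatorname{ord}_u\bar\varepsilon),$$
where $\varepsilon$ is a $t$-adic unit and $\Gamma$ is ordered lexicographically. Let $\rho:L^*\to\mathbf Z/3$ be the second coordinate modulo 3. It kills $K^*$.

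We claim that $\rho$ kills $N_Z(L)$. Let $L'/L$ be finite with $Z(L')\neq\emptyset$. Since $v$ is a composite of two complete discrete valuations, it extends uniquely to $L'$, and $[L':L]=ef$. Here $e=[\Gamma':\Gamma]$ is the index of value groups and $f$ is the residue degree over $\kappa$. Thus
$$v(N_{L'/L}L'^*)=ef\,\Gamma'.$$

If $3\mid f$, this group lies in $3\Gamma$. If $3\nmid f$, Lemma 2.2 forces $v(t)\in3\Gamma'$. Then $\Gamma'$ contains $\Gamma_1=\frac13\mathbf Z\oplus\mathbf Z$ with index $e/3$, so
$$e\Gamma'\subset3\Gamma_1=\mathbf Z\oplus3\mathbf Z.$$
The claim follows in both cases, and $\rho$ factors through $B(L)$.

Now put $x=u$ and $w=e_1$ in (2). Modulo $t$, the equation becomes $uy=\bar c$. Hensel's lemma gives a point $p\in X(L)$ with $\rho((x/y)(p))=2$. Hence $\rho\Phi(p-P_1)=2$. So $A_0(X_L)/3\neq0$, and $3\mid\operatorname{Tor}(X)$. ∎

**Remark 2.3.** If $\operatorname{char}K\neq3$, one may take $\ell=t(x+y)$ in (b). The resulting cubic is smooth and the proof is unchanged.

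This gives example (1). Its right side is a smooth plane cubic, congruent modulo 7 to the norm form $u^3+2v^3+4w^3-6uvw$ of $\mathbf F_7(\sqrt[3]2)$.

Over $\mathbf C$, the form $xy(x+y)$ is equivalent to $x^3+y^3$. So we also obtain *diagonal* pointed cubics over $E_n$ with $A_0(X)\neq0$, for all $3\le N\le3^{n-1}+1$.

## 3. Cobordism classes of 3-anisotropic varieties

### 3.1. Background

Put $\exp(x)=x+b_1x^2+b_2x^3+\cdots$, with the $b_i$ indeterminates of degree $i$. The coefficients of the formal group law
$$x+_Fy=\exp(\exp^{-1}x+\exp^{-1}y)$$
generate the Lazard ring $\mathbf L\subset\mathbf Z[b_1,b_2,\dots]$. Write $[m](x)$ for the formal $m$-fold sum, and set
$$[3](x)=\sum_{i\ge1}\gamma_ix^i,\qquad v_n=\gamma_{3^n},\qquad I_n=(\gamma_i: i<3^n),\qquad J=3\mathbf L+\mathbf L_{>0}.$$

The following facts are standard [Ra, Appendix A2]. One has $I_0=0$, $v_0=3$ and $I_{n+1}=I_n+(v_n)$. The ring $\mathbf L/3$ is a graded polynomial ring over $\mathbf F_3$, and $v_1,v_2,\dots$ belong to a system of polynomial generators. Consequently
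$$\mathbf L/I_n\text{ is a domain},\qquad v_n\notin I_n,\qquad v_n\notin I_n+J^2\ \text{ for } n\ge1. \tag{5}$$

Let $\tau$ be the multiplicative characteristic class with $\tau(M)=c_1(M)/\exp c_1(M)$ for line bundles $M$. For $W$ smooth and projective over a field, with line bundles $M_1,\dots,M_s$, put
$$\langle W;M_1,\dots,M_s\rangle=\deg\Big(\tau(T_W)\prod_j\exp c_1(M_j)\Big).$$
For $s=0$ this is the cobordism class $[W]$. It lies in $\mathbf L$ over any field [Me, Theorem 8.2]. We note:

$(*)$ *Over an infinite field, $\langle W;M_1,\dots,M_s\rangle$ is an $\mathbf L$-linear combination of classes of smooth closed subschemes of $W$.*

Indeed, write each $M_j$ as a difference of very ample bundles and expand by the formal group law. Then apply Bertini's theorem and adjunction to each monomial. By extension of scalars, $\langle W;M_1,\dots,M_s\rangle$ lies in $\mathbf L$ over every field.

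In characteristic 0 we also use algebraic cobordism $\Omega_*$. We need its pull-backs, push-forwards, Chern classes and localization sequence, and the following results of Levine and Morel [LM, Theorems 4.3.7, 4.4.7, 4.5.1].

- $\Omega_*(\text{point})=\mathbf L$, and $\Omega_*(Y)/\mathbf L_{>0}\Omega_*(Y)=CH_*(Y)$.
- (Generalized degree formula.) Choose any projective resolution $\tilde V\to V$ of each integral closed subscheme $V\subset Y$. Then the classes $[\tilde V\to Y]$ generate $\Omega_*(Y)$ over $\mathbf L$. If $W'\to W$ is a generically finite morphism of degree $\delta$ between integral smooth projective varieties, then $[W'\to W]-\delta[W\to W]$ is an $\mathbf L$-combination of such classes with $\dim V<\dim W$.

### 3.2. A transfer theorem

Say that a field *satisfies $(H_n)$* if $\langle W;M_1,\dots,M_s\rangle\in I_n$ for every smooth projective 3-anisotropic $W$ over it, every $s\ge0$, and all line bundles $M_j$ on $W$.

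An algebraically closed field satisfies $(H_0)$, since such a $W$ is empty.

A finite field $\kappa$ satisfies $(H_1)$. To see this, take $W$ connected, with field of constants $\kappa'$. By the Lang–Weil estimates, $3\mid[\kappa':\kappa]$. The number $\langle W;M_1,\dots,M_s\rangle$ computed over $\kappa$ is $[\kappa':\kappa]$ times the number computed over $\kappa'$, so it lies in $3\mathbf L=I_1$.

**Theorem 3.1.** *Let $K$ be a complete discretely valued field of characteristic 0, with perfect residue field $\kappa$ of characteristic different from 3. If $\kappa$ satisfies $(H_n)$, then $K$ satisfies $(H_{n+1})$.*

For algebraically closed $\kappa$ this follows from Esnault–Levine–Wittenberg [ELW, Theorem 5.1]. The general statement is modelled on the Conner–Floyd theorem for fixed-point-free actions of elementary abelian $p$-groups; see [Ha] for algebraic results on such actions.

*Proof.* By $(*)$, it suffices to show that $[W]\in I_{n+1}$ for every connected smooth projective 3-anisotropic $W$ over $K$.

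**Step 1.** Suppose that $W$ has a regular flat projective model $\mathcal W$ over $\mathcal O$ such that
$$\operatorname{div}(t)=\sum_{i=1}^s m_iD_i,$$
with each $D_i$ smooth over $\kappa$. The index of $W$ divides $m_i$ times the index of $D_i$ [GLL, Theorem 8.2]. So $D_i$ is 3-anisotropic whenever $3\nmid m_i$.

Embed $\mathcal W$ in some $\mathbf P^M_{\mathcal O}$, with normal bundle $\mathcal N$. Put $T=T_{\mathbf P^M/\mathcal O}|_{\mathcal W}-\mathcal N$ in $K^0(\mathcal W)$. Then
$$T|_W=T_W,\qquad T|_{D_i}=T_{D_i}+\mathcal O(D_i)|_{D_i}-1. \tag{6}$$

Each nonconstant monomial in the Cartier divisors $D_i$ defines a class in $CH_*(\mathcal W_\kappa)$, independent of the order of the factors [Fu, §§2.4, 20.1]. For $G\in\mathbf L[[x_1,\dots,x_s]]$ with $G(0)=0$, set
$$\textstyle\int G=\deg_\kappa\big(\tau(T)\cap G(\exp D_1,\dots,\exp D_s)\big).$$
This functional is $\mathbf L$-linear and kills all series of sufficiently high order. By (6),
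$$\textstyle\int x_i\,x_{j_1}\cdots x_{j_m}=\langle D_i;\mathcal O(D_{j_1}),\dots,\mathcal O(D_{j_m})\rangle .$$
So $\int$ takes values in $\mathbf L$. Let $\mathfrak b$ be the ideal generated by the $x_i$ with $3\nmid m_i$. By $(H_n)$ for $\kappa$, we have $\int\mathfrak b\subset I_n$.

Put $S=[m_1](x_1)+_F\cdots+_F[m_s](x_s)$. Then
$$S(\exp D_1,\dots,\exp D_s)=\exp\Big(\sum m_iD_i\Big).$$
The divisor $\sum m_iD_i$ is principal, so its product with each $D_j$ is zero. Since specialization preserves degrees, we get
$$\textstyle\int S=\deg\big(\tau(T)\cap[\mathcal W_\kappa]\big)=[W],\qquad \int SG=0\ \text{ if } G(0)=0.$$

Let $A$ be the formal sum of the series $[m_i/3](x_i)$ over the indices $i$ with $3\mid m_i$. Then $S\equiv[3](A)$ modulo $\mathfrak b$. Put $q=3^n$ and $\mu_j=\int A^j$ for $j\ge1$. Modulo $I_n$ we obtain
$$[W]\equiv v_n\mu_q+\sum_{i>q}\gamma_i\mu_i,\qquad 0\equiv v_n\mu_{q+j}+\sum_{i>q}\gamma_i\mu_{i+j}\quad(j\ge1).$$
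We have $\mu_j=0$ for large $j$. By (5) and descending induction, the second congruence gives $\mu_j\in I_n$ for all $j>q$. The first then gives $[W]\in I_n+(v_n)=I_{n+1}$.

**Step 2.** For general $W$, we use induction on $\dim W$. Choose an integral flat projective model of $W$. Since 3 is invertible in $\mathcal O$, Gabber's theorem [IT, Theorem 2.4] gives a projective alteration of this model of degree $\delta$ prime to 3. Its source is regular, and its special fibre is supported on a strict normal crossings divisor.

The generic fibre $W'$ of the source maps to $W$, so it is 3-anisotropic. By Step 1, $[W']\in I_{n+1}$.

By the generalized degree formula, $[W']-\delta[W]$ is an $\mathbf L$-combination of classes of smooth projective varieties of smaller dimension that map to $W$. These classes lie in $I_{n+1}$ by induction. So $\delta[W]\in I_{n+1}$. As $3\in I_{n+1}$, we conclude that $[W]\in I_{n+1}$. ∎

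**Corollary 3.2.** *Let $K$ be as in (I) or (II), and let $Y$ be a projective 3-anisotropic $K$-scheme, possibly singular. Then the push-forward $\Omega_*(Y)\to\mathbf L$ has image in $I_h$.*

*Proof.* By Theorem 3.1, $K$ satisfies $(H_h)$. The group $\Omega_*(Y)$ is generated by smooth projective varieties mapping to $Y$, and these are 3-anisotropic. ∎

## 4. Proof of Theorem A

In this section $K$ is as in (I) or (II), and $q=3^h$. We write $\xi$ for the first Chern class of $\mathcal O(1)$ in algebraic cobordism.

Theorem B(a), together with (4), gives the required examples for $3\le N\le q+1$. It remains to exclude $N\ge q+3$ and to construct an example with $N=q+2$.

### 4.1. There is no 3-torsion for $N\ge q+3$

Put a rational point of $X$ at $(1:0:\dots:0)$, and write the equation as $x_0^2f_1+x_0f_2+f_3$. Lines in $X$ through this point correspond to the points of $\{f_1=f_2=f_3=0\}\subset\mathbf P^{N-1}$.

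Choose a linear subspace $\mathbf P^{q+1}\subset\{f_1=0\}$, and let $Y\subset\mathbf P^{q+1}$ be defined by $f_2=f_3=0$. Outside $Y$, the bundle $\mathcal O(2)\oplus\mathcal O(3)$ has a nowhere vanishing section. By localization, its top Chern class comes from $\Omega_*(Y)$. That class is
$$[2](\xi)\cdot[3](\xi)\equiv2v_h\,\xi^{q+1}\pmod{I_h}.$$
Its push-forward to $\mathbf L$ is congruent to $2v_h$, so it does not lie in $I_h$. By Corollary 3.2, $Y$ is not 3-anisotropic.

Hence $X$ contains a line over some extension $K'/K$ of degree prime to 3. So $\operatorname{Tor}(X)$ divides $2[K':K]$ and is prime to 3.

### 4.2. An obstruction for $N=q+2$

**Proposition 4.1.** *Let $X\subset\mathbf P^{q+2}_K$ be a pointed cubic. If every curve in $X$ has degree divisible by 3, then $3\mid\operatorname{Tor}(X)$.*

*Proof.* Put $d=\dim X=q+1$ and $m=\operatorname{Tor}(X)$. Fix $P\in X(K)$.

The generic point of $X$ minus $P$ is killed by $m$ in $CH_0(X_{K(X)})$. So $m([\Delta]-[X\times P])$ is rationally equivalent to a cycle with no component dominating the first factor of $X\times X$.

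The kernel of $\Omega_d(X\times X)\to CH_d(X\times X)$ consists of $\mathbf L$-combinations of resolutions of subvarieties of dimension less than $d$. These do not dominate the first factor either. Hence, in $\Omega_d(X\times X)$,
$$m([\Delta]-[X\times P])=\sum_i\lambda_i\,\big[(u_i,u_i'):V_i\to X\times X\big].$$
Here $V_i$ is integral, smooth and projective, $\lambda_i\in\mathbf L_{d-\dim V_i}$, and $u_i$ is not dominant. Since we may choose the resolutions freely, we may assume that $u_i$ factors as
$$V_i\xrightarrow{\ \pi_i\ }D_i\xrightarrow{\ j_i\ }X,$$
where $D_i$ is a projective resolution of $u_i(V_i)$. In particular, $\dim D_i\le d-1$.

Multiply the identity by $\mathrm{pr}_2^*\xi$ and push forward to the first factor. This gives
$$m\xi=\sum_i j_{i*}\beta_i,\qquad \beta_i=\lambda_i\,\pi_{i*}u_i'^*\xi\in\Omega_{d-1}(D_i).$$

*Claim: if $D_i$ is not 3-anisotropic, then $\beta_i\in J\,\Omega_*(D_i)$.*

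Since $\Omega_*/J\Omega_*=CH_*/3$, we must show that $\beta_i$ vanishes in $CH_{d-1}(D_i)/3$. This is clear if $\dim V_i<d$ or $\dim D_i<d-1$. Otherwise $\pi_{i*}u_i'^*c_1(\mathcal O(1))=e_i[D_i]$ in the Chow group, for some integer $e_i$. Choose a closed point $z\in D_i$ of degree prime to 3. By the projection formula, the 1-cycle $u'_{i*}\pi_i^*[z]$ on $X$ has degree $e_i\deg z$. The hypothesis gives $3\mid e_i$, which proves the claim.

Write $m\xi=\alpha+\beta$, where $\alpha$ is the sum of the terms with $D_i$ 3-anisotropic. By the claim, $\beta\in J\,\Omega_*(X)$. Squaring gives
$$m^2\xi^2=\alpha(\alpha+2\beta)+\beta^2.$$
Push this forward to $\mathbf L$. The first term on the right lands in $I_h$, by the projection formula and Corollary 3.2. The second lands in $J^2$.

On the other hand, the push-forward of $\xi^2$ from $X$ equals that of $\xi^2\cdot[3](\xi)$ from $\mathbf P^{q+2}$. This is congruent to $v_h$ modulo $I_h$. Therefore $m^2v_h\in I_h+J^2$, and (5) forces $3\mid m$. ∎

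### 4.3. A cubic with no curve of degree prime to 3

**Lemma 4.2.** *Let $X=\{f=0\}$ be a smooth cubic of dimension at least 3 over $K$. If $X$ contains a curve of degree prime to 3, then it contains a line over an extension of degree prime to 3.*

*Proof.* Let $C$ be an integral curve of degree $e$ prime to 3. By Chow's moving lemma, $C$ is rationally equivalent to a cycle disjoint from $C$. Some component $C'$ of that cycle has degree $e'$ prime to 3.

For $(p,p')\in C\times C'$, write
$$f(ap+bp')=a^2b\,f_{21}(p,p')+ab^2f_{12}(p,p').$$
The coefficients $f_{21}$ and $f_{12}$ are sections of $\mathcal O(2,1)$ and $\mathcal O(1,2)$. Their common zero locus in $C\times C'$ supports a zero-cycle of degree $5ee'$, the localized top Chern class. So it has a closed point of degree prime to 3. At that point $p\neq p'$, and the line joining $p$ and $p'$ lies in $X$. ∎

By (4), there is a smooth cubic form $g$ as in (3), in $q=3r$ variables, with coefficients in $k_0(t_1,\dots,t_n)$. We take the uniformizer $t$ in this field too. Define
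$$X\subset\mathbf P^{q+2}_K:\qquad f=x^2y+y^2z+tz^2x-g(w)=0. \tag{7}$$
This cubic is smooth, since $f$ is a sum of smooth forms in separate variables. It contains the point $(1:0:\dots:0)$.

**Lemma 4.3.** *The cubic (7) contains no line over a finite extension $K'/K$ of degree prime to 3.*

*Proof.* Normalize the valuation by $v(t)=1$. Then $v(K'^*)=\frac1e\mathbf Z$ with $3\nmid e$. Give the six blocks of variables the following weights:

| block | $x$ | $y$ | $z$ | $w_0$ | $w_1$ | $w_2$ |
|---|---|---|---|---|---|---|
| weight | $1/9$ | $-2/9$ | $4/9$ | $0$ | $1/3$ | $2/3$ |

For every monomial of $f$, the valuation of its coefficient is at least its total weight. Equality holds for $x^2y$, $y^2z$ and $tz^2x$.

For a nonzero vector $p$ over $K'$, let $\nu(p)$ be the minimum, over its coordinates, of valuation plus weight. The six weights are distinct modulo $\frac1e\mathbf Z$. So the minimum is attained in exactly one block, which we call the *type* of $p$.

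Suppose $p$ has type $w_i$. Then $v(g(w))=3\nu(p)$ by Lemma 2.2, while the other three terms of $f(p)$ have larger valuation. So $f(p)\ne0$. Every point of $X(K')$ therefore has type $x$, $y$ or $z$.

Suppose that $X_{K'}$ contains a line. Choose a point on it, and a second point at which the coordinate giving the type of the first vanishes. The two points have different types. We may name them $p,p'$ so that the ordered pair of types is $(x,y)$, $(y,z)$ or $(z,x)$.

Consider the coefficient of $s$ in $f(p+sp')$. Each of its terms has valuation at least $2\nu(p)+\nu(p')$. Equality requires that both coordinates taken from $p$ lie in the type block of $p$, and that the coordinate taken from $p'$ lies in the type block of $p'$. Exactly one term attains equality. In the three cases it is
$$x(p)^2y(p'),\qquad y(p)^2z(p'),\qquad tz(p)^2x(p').$$
So the coefficient is nonzero, which is a contradiction. ∎

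By Lemmas 4.2 and 4.3, every curve on (7) has degree divisible by 3. Proposition 4.1 gives $3\mid\operatorname{Tor}(X)$. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem C

### 5.1. Adding variables

Let $k$ be a field of characteristic 0. Let $f\neq0$ be a cubic form on a vector space $V$ that vanishes on a subspace $\Lambda$ of dimension at least 2. Put $Y=\{f=0\}$, which may be singular. Fix $P\in\mathbf P(\Lambda)(k)$ and set
$$\bar C(Y)=CH_0(Y)/\big(2CH_0(Y)+\mathbf Z[P]\big).$$

For $x\in V$ and $y\in\Lambda$, write
$$f(x+y)=f(x)+f_1(x,y)+Q(x,y),$$
where $f_1$ has bidegree $(2,1)$ and $Q$ has bidegree $(1,2)$. For a subspace $\Lambda'\subset\Lambda$, define a cubic over $k((t))$ by
$$Y'\subset\mathbf P(V\oplus\Lambda'):\qquad f(x)+t\,Q(x,y)=0.$$
It contains $\mathbf P(\Lambda\oplus\Lambda')$, and its section by $y=0$ is $Y_{k((t))}$.

**Proposition 5.1.** *The natural map $\bar C(Y)\to\bar C(Y')$ is injective.*

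*Proof.* Define $\sigma:Z_0(\mathbf P(V))\to\bar C(Y)$ by sending closed points on $Y$ to their classes and all other closed points to 0. We use two facts.

(i) The intersection of $Y$ with any 1-cycle on $\mathbf P(V)$ is zero in $\bar C(Y)$. Indeed, $CH_1(\mathbf P(V))$ is generated by a line in $\mathbf P(\Lambda)$, and its intersection with $Y$ is $3[P]$.

(ii) Suppose $x\in\mathbf P(V)(k')$ and $y\in\mathbf P(\Lambda)(k')$ satisfy $Q(x,y)=0$, with $k'/k$ finite. Then $\sigma$ kills the push-forward of $[x]$. To see this, we may assume $x\in Y$ and $x\neq y$. Then $f(ax+by)=a^2bf_1(x,y)$. So the line through $x$ and $y$ either lies in $Y$ or meets it in $[x]+2[y]$. In both cases $[x]\equiv[P]$ modulo 2 over $k'$.

We construct a left inverse $\sigma'$. Send a closed point of $Y'$ with $x=0$ to 0. Push any other closed point forward to $\mathbf P(V)_{k((t))}$, specialize it to a zero-cycle on $\mathbf P(V)_k$, and apply $\sigma$. On cycles coming from $Y$, the map $\sigma'$ is the natural map to $\bar C(Y)$.

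It remains to show that $\sigma'(\operatorname{div}\psi)=0$ for every nonzero rational function $\psi$ on the normalization $C$ of an integral curve in $Y'$. This is trivial if $x$ vanishes on $C$. If $y$ vanishes on $C$, it follows from specialization of Chow groups on $Y$.

Otherwise, choose a regular projective model $\mathcal C$ of $C$ over $k[[t]]$ on which the maps to $\mathbf P(V\oplus\Lambda')$, $\mathbf P(V)$ and $\mathbf P(\Lambda')$ are all morphisms. Call the second morphism $\mathbf x$. Locally on $\mathcal C$ we can write $(x,y)=(\alpha x^\circ,\beta y^\circ)$, where the vectors $x^\circ,y^\circ$ vanish nowhere and the functions $\alpha,\beta$ have no common zero. The equation of $Y'$ becomes
$$\alpha^2f(x^\circ)=-t\beta^2Q(x^\circ,y^\circ). \tag{8}$$

Let $\Sigma\subset\mathcal C$ be the zero set of $Q(x^\circ,y^\circ)$. By (ii), $\sigma\mathbf x_*$ kills every closed point of $\Sigma$. By (8), the points of $C$ with $\alpha=0$ lie in $\Sigma$, and hence so do their closures. Therefore
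$$\sigma'(\operatorname{div}\psi)=\sigma\mathbf x_*(H\cdot\mathcal C_k),$$
where $H$ is the horizontal part of the divisor of $\psi$ on $\mathcal C$. If $\mathbf x$ maps $\mathcal C$ into $Y$, this is zero by specialization.

So assume that $G=\mathbf x^*Y$ is a divisor. By (8),
$$G\equiv\mathcal C_k+\operatorname{div}Q(x^\circ,y^\circ)\pmod 2 .$$
Write $\mathcal C_k=E+E'$, where $E$ collects, with their multiplicities, the components that map into $Y$. The congruence shows that every component of $E'$ of odd multiplicity lies in $\Sigma$. It follows that the same holds for $G-E$. In particular,
$$\sigma'(\operatorname{div}\psi)=\sigma\mathbf x_*(H\cdot E).$$

Since $\mathbf x(|E|)\subset Y$, the map $\sigma\mathbf x_*$ is well defined on $CH_0(|E|)$. The divisor $H$ is linearly equivalent to a vertical divisor. So it suffices to prove $\sigma\mathbf x_*(\Gamma\cdot E)=0$ for each component $\Gamma$ of $\mathcal C_k$.

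If $\Gamma\subset|E|$, then $\Gamma\cdot E=-\Gamma\cdot E'$ in $CH_0(\Gamma)$. Modulo 2, the latter cycle is supported on $\Sigma$, so it is killed.

If $\Gamma\not\subset|E|$, then $\Gamma$ meets both $E$ and $G$ properly. Modulo 2, the cycle $\Gamma\cdot(G-E)$ is supported on $\Sigma$. Hence, by (i),
$$\sigma\mathbf x_*(\Gamma\cdot E)=\sigma\mathbf x_*(\Gamma\cdot G)=\sigma(Y\cdot\mathbf x_*\Gamma)=0.\qquad∎$$

### 5.2. Iteration and smoothing

By [EGS, Corollary 1.4], a very general complex cubic threefold $Y_0$ has no decomposition of the diagonal. Choose a line $\mathbf P(\Lambda_0)\subset Y_0$ and a point $P$ on it.

Let $L_0=\mathbf C(Y_0)$, and let $\delta\in Y_0(L_0)$ be the generic point. Then $\delta-P\neq0$ in $A_0(Y_{0,L_0})$. This group is killed by 2, so $\delta\neq0$ in $\bar C(Y_{0,L_0})$.

Put $L_j=L_{j-1}((t_j))$. Apply Proposition 5.1 $n$ times, always choosing $\Lambda'$ defined over $\mathbf C$. At step $j$, the new linear space is $\Lambda_j=\Lambda_{j-1}\oplus\Lambda'$. It still has codimension 3, and its dimension can be any integer from $\dim\Lambda_{j-1}$ to $2\dim\Lambda_{j-1}$.

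For every $N$ with $4\le N\le2^{n+1}+2$, we thus obtain a cubic $Y_n=\{f_n=0\}\subset\mathbf P^N$ with coefficients in $\mathbf C[t_1,\dots,t_n]$ such that
$$\delta-P\notin2\,CH_0(Y_{n,L_n}). \tag{9}$$
The point $\delta$ is smooth on $Y_n$, because it is smooth on the linear section $Y_0$.

Choose a smooth complex cubic form $\Psi$ on $\mathbf P^N$ that vanishes at $P$. The pencil spanned by $f_n$ and $\Psi$ has finitely many singular members. So for some $M\ge2$,
$$X=\{f_n+t_n^M\Psi=0\}$$
is a pointed cubic over $\mathbf C(t_1,\dots,t_n)$.

Embed $E_n$ in $L=L_n((\epsilon))$ by
$$\sum a_jt_n^j\longmapsto\sum a_jt_n^j\epsilon^{2j}\qquad(a_j\in E_{n-1}).$$
Over $L$, replace the last block of variables $y$ by $y/\epsilon$. The equation of $X_L$ becomes
$$f_n(x,y)+t_n^M\epsilon^{2M}\Psi(x,y/\epsilon)=0.$$
Since $2M>3$, this defines a model over $L_n[[\epsilon]]$ with special fibre $Y_{n,L_n}$.

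By Hensel's lemma, $\delta$ lifts to a point $\tilde\delta\in X(L)$. The class $\tilde\delta-P$ specializes to $\delta-P$. By (9) it is not divisible by 2, so it cannot have odd order. Hence $2\mid\operatorname{Tor}(X_{E_n})$. ∎

## References

[BBPZ] C. Böhning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, *Stable irrationality of quartic hypersurfaces*, arXiv:2611.15702.

[CL] A. Chatzistamatiou, M. Levine, *Torsion orders of complete intersections*, Algebra & Number Theory 11 (2017), 1779–1835.

[CT] J.-L. Colliot-Thélène, *Non rationalité stable d'hypersurfaces cubiques sur des corps non algébriquement clos*, arXiv:1606.06982.

[CTP] J.-L. Colliot-Thélène, A. Pirutka, *Hypersurfaces quartiques de dimension 3 : non-rationalité stable*, Ann. Sci. Éc. Norm. Supér. 49 (2016), 371–397.

[EGS] P. Engel, O. de Gaay Fortman, S. Schreieder, *Matroids and the integral Hodge conjecture for abelian varieties*, arXiv:2507.15704.

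[ELW] H. Esnault, M. Levine, O. Wittenberg, *Index of varieties over Henselian fields and Euler characteristic of coherent sheaves*, J. Algebraic Geom. 24 (2015); arXiv:1207.1883.

[EW] H. Esnault, O. Wittenberg, *On the cycle class map for zero-cycles over local fields*, Ann. Sci. Éc. Norm. Supér. 49 (2016); arXiv:1305.1182.

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[GLL] O. Gabber, Q. Liu, D. Lorenzini, *The index of an algebraic variety*, Invent. Math. 192 (2013).

[Ha] O. Haution, *Dimension of fixed loci of diagonalizable groups via algebraic cobordism*, arXiv:2602.17451.

[Ho] J. Hotchkiss, *The rationality problem for hypersurfaces of degree at least five*, arXiv:2610.10509.

[IT] L. Illusie, M. Temkin, *Gabber's modification theorem (log smooth case)*, Exposé X, Astérisque 363–364 (2014).

[KK] K. Kato, T. Kuzumaki, *The dimension of fields and algebraic K-theory*, J. Number Theory 24 (1986), 229–244.

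[LM] M. Levine, F. Morel, *Algebraic Cobordism*, Springer, 2007.

[Ma] D. Madore, *Équivalence rationnelle sur les hypersurfaces cubiques de mauvaise réduction*, J. Number Theory 128 (2008).

[Me] A. Merkurjev, *Algebraic oriented cohomology theories*, Contemp. Math. 300 (2002).

[Ra] D. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS Chelsea, 2004.
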